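\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}\newcommand{\fn}{\mathfrak n}
\newcommand{\sh}{\mathbin{\sqcup\!\sqcup}}
\newcommand{\pg}[1]{\langle #1\rangle}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\BAR}{Bar}

\begin{document}
\title[The Broadhurst--Kreimer conjecture]{The motivic Broadhurst--Kreimer conjecture in depth at most six}
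\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M32; Secondary 11F67, 11F75}
\keywords{multiple zeta values; depth; period polynomials; Steinberg module; Eisenstein series}

\begin{abstract}
We prove the motivic Broadhurst--Kreimer conjecture in every weight and every depth at most $6$. In this range the depth-graded motivic Lie algebra is generated by the zeta elements and by one element of depth $4$ for each cusp form, and its only relations come from period polynomials. The main step is to show that integral polylogarithm symbols span the Koszul dual of the Steinberg module of $\Z^n$ for $n\le6$.
\end{abstract}
\maketitle

\section{Introduction}
For positive integers $n_1,\dots,n_r$ with $n_r\ge2$, the number
\[
\zeta(n_1,\dots,n_r)=\sum_{0<k_1<\dots<k_r}k_1^{-n_1}\cdots k_r^{-n_r}
\]
is called a multiple zeta value of weight $n_1+\dots+n_r$ and depth $r$. Let $D_r\cZ_N$ be the $\Q$-span of the values of weight $N$ and depth at most $r$. Let $D_r\cZ_N^{\mathfrak m}$ be the corresponding space of motivic multiple zeta values \cite{Br1}, which maps onto $D_r\cZ_N$. We write
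\[
\mathbb E=\frac{s^2}{1-s^2},\qquad \mathbb O=\frac{s^3}{1-s^2},\qquad \mathbb S=\frac{s^{12}}{(1-s^4)(1-s^6)}.
\]
The coefficient of $s^k$ in $\mathbb S$ is the dimension of the space $S_k$ of cusp forms of weight $k$ and level one. Define $b(N,r)$ by
\begin{equation}\label{BK}
\sum_{N,r\ge0}b(N,r)s^Nt^r=\frac{1+\mathbb Et}{1-\mathbb Ot+\mathbb St^2-\mathbb St^4}.
\end{equation}
In 1997, Broadhurst and Kreimer \cite{BK} conjectured that $D_r\cZ_N/D_{r-1}\cZ_N$ has dimension $b(N,r)$. The motivic form of their conjecture is the following.

\begin{conj}\label{conj}
(Cf.\ \cite{BK,Br2}) For all $N$ and $r$ we have
\[
\dim D_r\cZ^{\mathfrak m}_N/D_{r-1}\cZ^{\mathfrak m}_N=b(N,r).
\]
\end{conj}

Depths $2$ and $3$ go back to Zagier and Goncharov, who related the problem to the cohomology of $GL_r(\Z)$ \cite{G1,G2}. In 2019, assuming a corrected form of a computation of Horozov \cite{Ho}, Goncharov \cite{G3} showed that the double shuffle relations give all motivic relations in depth $4$.

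Brown \cite{Br2} restated Conjecture \ref{conj} in terms of the motivic Lie algebra $\mathfrak g$, which is free on elements $\sigma_3,\sigma_5,\dots$. Let $\mathfrak d$ be its associated graded for the depth filtration. An element of $\mathfrak d$ of depth $r$ is a polynomial in $r$ variables, and $\sigma_{2n+1}$ gives $x^{2n}$. Put $V=x^2\Q[x^2]$. Let $R\subset V\otimes V$ consist of the antisymmetric polynomials $f=\sum c_{ij}x^{2i}y^{2j}$ with
\begin{equation}\label{period}
f(x,y)+f(y,z)+f(z,x)=0\qquad\text{for }x+y+z=0.
\end{equation}
Its part of degree $k-2$ has dimension $\dim S_k$. By a theorem of Ihara and Takao and the depth-parity theorem, $\frac12\sum c_{ij}\{\sigma_{2i+1},\sigma_{2j+1}\}$ has depth at least $4$ for $f\in R$. Let $\fc(f)$ be its class in depth $4$, the $\sigma_{2n+1}$ being the generators chosen in \cite{Br3}.

Brown predicted that $V$ and $\fc(R)$ generate $\mathfrak d$ with the relations $R$ only. He pointed out that relations between the generators of depths $1$ and $4$, which can first occur in depth $5$, had not been excluded. Enriquez and Lochak \cite{EL} connected this prediction with Koszul algebras.

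We settle these questions up to depth $6$.

\begin{theorem}\label{thm-main}
Conjecture \ref{conj} holds for $r\le6$ and all $N$.
\end{theorem}

\begin{theorem}\label{thm-Lie}
In depths at most $6$, the Lie algebra $\mathfrak d$ coincides with the Lie algebra generated by $V$ in depth $1$ and by a copy $\fc(R)$ of $R$ in depth $4$, subject only to the relations $R$ in depth $2$.
\end{theorem}

The upper bound in the proof reaches one depth further.

\begin{theorem}\label{thm-upper}
For $r\le7$ and all $N$ we have
\[
\dim D_r\cZ_N\le\dim D_r\cZ_N^{\mathfrak m}\le\sum_{i\le r}b(N,i).
\]
\end{theorem}

We do not prove Conjecture \ref{conj} for $r\ge7$. The restriction comes from Theorem \ref{thm-St} on the bar complex of the Steinberg module of $\Z^n$. Over a field this complex was studied by Miller, Nagpal and Patzt \cite{MNP}, by Miller, Patzt and Wilson \cite{MPW}, and by Charlton, Radchenko and Rudenko \cite{CRR}. Its exactness over $\Z$ is conjectured in \cite{CRR} and is closely related to the connectivity conjecture of Rognes.

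Several ideas below are borrowed. Filtering by a linear form is Maazen's method, as used by Church and Putman \cite{CP}. The comparison of polygons with Voronoi cones is Goncharov's \cite{G2,G3}. The Hopf algebra in Section \ref{sec-proof} is due to Ash, Miller and Patzt \cite{AMP}; see also \cite{BCGP}. Deng \cite{De} applied Franke's theorem near the top degree with trivial coefficients. A relation between $\fc$ and critical $L$-values was conjectured by Yasuda (see \cite{Br2}).

Section \ref{sec-pre} contains the lemmas on Steinberg modules and Eisenstein series. Theorems \ref{thm-main}--\ref{thm-upper} are proved in Section \ref{sec-proof}. The Appendix lists some explicit cycles.

\section{Preliminaries}\label{sec-pre}
Let $L\cong\Z^n$ and $\Gamma=\Gamma_n=GL(L)$. A \emph{line} is a direct summand of rank one, which we name by either generator. For a set $S$ of lines, the Orlik--Solomon algebra of $S$ over $\Q$ is a direct sum of pieces $\St_S(L')$, indexed by the summands $L'$ of $L$ \cite{OT}. We omit $S$ when it contains all lines. Then $\St(L)$ is the Steinberg module. The bar complex $K_S(L)$ has in degree $p$ the term
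\[
\bigoplus_{L=L_1\oplus\dots\oplus L_p,\ L_i\ne0}\St_S(L_1)\otimes\dots\otimes\St_S(L_p).
\]
We call $S$ \emph{Koszul} if, for every summand $L'$, the complex $K_S(L')$ has homology only in its top degree. An increasing union of Koszul sets is Koszul.

Let $P_S(L)$ be the space of cycles of top degree. Its elements are combinations of words whose letters are lines. These spaces are stable under deconcatenation, and under the shuffle product for complementary summands. Let $Q_S$ be $P_S$ modulo products. The Eulerian idempotents show that $P_S$ is free commutative on $Q_S$ and that $Q_S\subset Q$. We say that elements of $Q_S$ \emph{lie in} $S$. Let $\partial_\ell$ and $\partial'_\ell$ remove the letter $\ell$ from the beginning and from the end of a word, and kill words which do not have it there. Then $\delta_\ell=\partial'_\ell-\partial_\ell$ is a component of the cobracket of the Lie coalgebra $Q$.

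For a basis $v_1,\dots,v_n$ of $L$ define $I(v_1)=[v_1]$ and
\begin{equation}\label{rec}
I(v_1,\dots,v_n)=I(v_1,\dots,v_{n-1})[v_n]+\sum_{i<n}I(\dots,v_i+v_{i+1},\dots)\big([v_i]-[v_{i+1}]\big).
\end{equation}
This is the symbol of an iterated integral, so it belongs to $P(L)$. Its class $\pg{v_1,\dots,v_n}$ in $Q(L)$ is called a \emph{polygon}. The polygon has vertices $x_0=0$, $x_i=v_1+\dots+v_i$, and sides $v_0=-x_n,v_1,\dots,v_n$. A \emph{polygon in $S$} is one whose sides and diagonals all belong to $S$.

We recall three facts from \cite{G1,CRR}. Polygons are invariant under rotation, and up to sign under reflection. They satisfy the shuffle relations both in the sides and in the vertices. Finally $\delta_\ell$ kills a polygon unless $\ell$ is a side, and
\begin{equation}\label{delta}
\delta_{v_i}\pg{v_1,\dots,v_n}=(\text{polygon without }x_i)-(\text{polygon without }x_{i-1}).
\end{equation}
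In particular, the sum over all ways of inserting one side (or vertex) into a cyclic order of the others vanishes. For $n\le4$ these \emph{insertion relations} give all relations among polygons with the same sides (or vertices). Indeed, they reduce such polygons to the $(n-1)!$ in which two given sides (or vertices) are adjacent. These are independent, as one sees from the words in the $v_i$ (or $x_i$), $i\ge1$.

A \emph{slab} is a set $\{v:|\lambda(v)|\le1\}$, where $\lambda:L\to\Z$ is a nonzero linear form. The polygons with given sides lie in a common slab, and so do those with given vertices.

\begin{lemma}\label{lem-pres}
For $n\le5$ the polygons span $Q(L)$. Their relations are spanned by relations among polygons with the same sides, by relations among polygons with the same vertices, and, only if $n=5$, by further relations each of which involves polygons in a single slab.
\end{lemma}
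\begin{proof}
The cones of Voronoi's perfect decomposition whose lines span $L_\Q$ form a resolution of $\St(L)$. Cones in complementary summands span a cone, and every cone is uniquely such a product of indecomposable ones. So these resolutions form a free graded commutative algebra. Hence $Q(L)=H_{2n-1}(X)$, where $X$ is the complex of indecomposable cones, graded by dimension. A polygon corresponds up to sign to the sum of its triangulations \cite{G2}. We need only consider chains of dimension $2n-1$ and $2n$.

\emph{Step 1. Cones which are not unimodular.} For $n\le4$ the only one is $D_4$, of dimension $10$. For $n=5$ the perfect lattices are $A_5$, $A_5^{+3}$ and $D_5$ \cite{Ma}. Call five lines an \emph{odd frame} if their generators span a sublattice of index $2$ and half their sum is in $L$.

The cone of $A_5^{+3}$ is simplicial. Its vectors $e_i+e_j\in\Z^6/\Z(1,\dots,1)$ correspond to the edges of $K_6$. Five independent ones form a basis unless they are a star, and stars are odd frames. Three stars use $12$ edges.

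View the roots of $D_5$ as signed edges on five vertices. Five independent roots form a basis unless they contain two disjoint digons, or consist of a digon and a disjoint unbalanced triangle. The latter sets are odd frames. A face with two disjoint digons contains $D_4$. If it spans, it is either $D_4\oplus\Z$, of dimension $11$ and without odd frames, or has larger dimension. The other faces are simplicial and have at most one odd frame for each digon. Three odd frames in such a face use at least $12$ roots.

Thus a cone of dimension at most $11$ contains at most two odd frames, and a spanning cone of dimension at most $10$ with none is unimodular. Let $Y_\sigma$ be the quotient complex of cones containing $\sigma$, and $Y$ that of cones containing an odd frame. The sequence
\[
0\to\bigoplus_{\{F,F'\}}Y_{F\cup F'}\to\bigoplus_FY_F\to Y\to0
\]
is exact in dimensions at most $11$. Each nonzero $Y_\sigma$ here computes the local homology of a $15$-manifold. So $H_j(Y)=0$ for $j\le10$, and we may discard these cones.

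\emph{Step 2. Graphic cones.} These are the $2$-connected subgraphs of the complete graphs $\{x_i-x_j\}$, where $x_0,\dots,x_n$ is an affine basis. The outerplanar ones form a subcomplex $O$, of dimension $2n-1$.

By Whitney's theorem a $3$-connected graph lies in only one complete graph. By Jonsson's theorem \cite{Jo}, the complex of $3$-connected graphs on $n+1$ given vertices has homology only in dimension $2n$.

Consider the remaining graphs. Filter them by the number of ways of covering their lines by two proper subspaces meeting in a line. These pairs of subspaces determine Tutte's decomposition into cycles and $3$-connected pieces \cite{Ox}. As the graph is not outerplanar, some virtual edge lies on a $3$-connected piece or on at least three pieces. Choose such an edge for each decomposition. Adding or deleting it does not change the decomposition, so the graded pieces are acyclic. The resulting contraction adds only virtual edges. It therefore keeps a cone inside every complete graph containing it.

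It follows that, modulo $O$, the graphic cones have homology only in dimension $2n$, spanned by chains inside single complete graphs.

\emph{Step 3. The complex $O$.} It is a direct sum over circuits $v_0+\dots+v_n=0$, and each summand is the dual complex of the boundary of $\overline M_{0,n+1}$. Its top cycles are the logarithmic forms of top degree. They are spanned by the polygons $\prod dt_i/\prod(t_i-t_{i+1})$ \cite{BCS}. A top cycle inside a complete graph is clearly a combination of polygons in that graph.

We claim that a top cycle inside a slab is a combination of polygons in the slab. Suppose $\lambda(v_i)=0$ and $n\ge3$. The form equals $\sum_j\omega_j\wedge d\log\frac{t_i-t_j}{t_i-t_l}$, where $\omega_j$ is its residue along $t_i=t_j$ and $l\neq i$ is fixed. The claim holds for $\omega_j$ by induction, and the wedge product inserts the side $v_i$ in several places. If no $\lambda(v_i)$ vanishes, call the coordinates $a_i$ or $b_j$ according to the sign of $\lambda$. The form is $G\prod dt/\prod(a_i-b_j)$. For $n=3$, $G$ is constant. For $n=5$ it is a multilinear $SL_2$-invariant, hence a combination of the products $\prod(a_i-b_{\tau(i)})$. In both cases we get alternating polygons.

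\emph{Step 4. Unimodular cones which are not graphic.} By Tutte's theorem \cite{Ox}, such a cone $\sigma$ has a minor $M^*(K_5)$ or $M^*(K_{3,3})$. If its dimension is at most $2n$, then $n=5$, it has ten lines, and its dual matroid is $M(K_{3,3})$ with one more element. A shortest circuit of this binary matroid is closed. So there is a hyperplane $\ker\lambda$, with $\lambda$ primitive, which remains spanned by lines of $\sigma$ after any one line is deleted. Every complete graph containing a facet of $\sigma$ then lies in the slab of $\lambda$. By Step 2 we can add to $\sigma$ a graphic chain in this slab so that the boundary lies in $O$.

Hence $H_{2n-1}(X/O)=0$, and $H_{2n}(X/O)$ is spanned by the chains of Steps 2 and 4. Step 3 finishes the proof.
\end{proof}

We now add lines one at a time. Let $w\notin S$, put $\bar L=L/w$, and let $\bar S$ be the image of $S$. For a summand $U$ of $\bar L$, put $P^S(U)=\bigoplus P_S(L')$ and $Q^S(U)=\bigoplus Q_S(L')$, where $L'\subset L$ runs over the lifts of $U$. Let $\pi$ be reduction modulo $w$. Let $J(U)\subset P^S(U)$ consist of the elements which vanish when $\pi$ is applied to the last letter. These spaces are closed under products.

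For $z\in P(L)$, the words of $z$ containing $w$ add up, modulo shuffle products, to $\ini(z)[w]$ for a unique $\ini(z)$. Directly from this definition,
\begin{equation}\label{in}
\delta_wz\equiv\ini(z)\ \text{modulo products},\qquad \partial_\ell\ini(z)=-\ini(\delta_\ell z)\quad(\ell\ne w).
\end{equation}

\begin{lemma}\label{lem-key}
Suppose that $S$ and $\bar S$ are Koszul, and that $\pi:Q^S(U)\to Q_{\bar S}(U)$ is onto for all $U$. Then $S\cup w$ is Koszul, and $\ini$ induces an isomorphism
\[
Q_{S\cup w}(L)/Q_S(L)\cong J(\bar L).
\]
Moreover, for $U\ne0$, the space $J(U)$ modulo products of elements of $J$ is the kernel of $\pi$ on $Q^S(U)$.
\end{lemma}
\begin{proof}
Deletion and restriction \cite{OT} give $\St_{S\cup w}(L')/\St_S(L')\cong\St_{\bar S}(L'/w)$ for $L'\ni w$. Let $C(\bar L)\subset K_{S\cup w}(L)/K_S(L)$ be the subcomplex in which the summand containing $w$ comes last. Its elements are $[a_1|\dots|a_p]u$ with $a_i\in\St_S$ and $u\in\St_{\bar S}$, and its top cycles form $J(\bar L)$. We show by induction on the rank that it has no other homology.

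Consider the two-sided bar complex $D$ of elements $[a_1|\dots|a_p]u[b_1|\dots|b_q]$, with $b_j\in\St_{\bar S}$. The usual homotopy shows that $D$ is quasi-isomorphic to $\bigoplus K_S(L')$, summed over the lifts of $\bar L$. So it has only top homology. Its top cycles are the sums $\Delta y=\sum\pm\,y'\cdot1\cdot\pi(y'')$ over the deconcatenations of $y\in P^S(\bar L)$.

Filter $D$ by the total rank of the $b_j$. The first step is $C(\bar L)$. The other pieces are $C(U)\otimes K_{\bar S}(U')$, and they have only the top homology $J(U)\otimes P_{\bar S}(U')$. Now $c\otimes\pi(y)$ is the leading term of $\Delta(c\sh y)$, and $\pi:P^S\to P_{\bar S}$ is onto. So all these classes lift to $D$, and the long exact sequence proves the assertion on $C$.

Choosing a multiplicative section of $\pi$, we also get $P^S\cong J\otimes P_{\bar S}$ as algebras. This gives the last statement.

Finally filter $K_{S\cup w}/K_S$ by the total rank to the right of the summand containing $w$. The pieces are $C\otimes K_S$, so there is only top homology, and it is the direct sum of the spaces $(J\cdot[w])\sh P_S$. The first two statements follow.
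\end{proof}

Fix a linear form $\varphi:L\to\Z$ and an integer $M\ge1$. We call $S$ \emph{admissible} if it contains all lines with $|\varphi|<M$ and none with $|\varphi|>M$. A polygon is \emph{strict} if its sides and diagonals have $|\varphi|<M$. If $\varphi(w)=M$, every polygon of $\bar L$ has a strict lift, obtained by lifting its vertices to $0\le\varphi<M$.

\begin{lemma}\label{lem-strip}
{\rm(i)} If polygons span $Q$ in all ranks less than $n$, then in rank $n$ every admissible set is Koszul, and so is the set of all lines.

{\rm(ii)} Let $T=\{|\varphi|\le M\}$. If $n\le5$, or if $n=6$ and $T$ is a slab, then $Q_T(L)$ is spanned by polygons in $T$.
\end{lemma}
\begin{proof}
(i) Take $\varphi\ne0$. The set $\{\varphi=0\}$ is Koszul by induction on $n$. Add the other lines in order of increasing $|\varphi|$. At each step $\bar S$ contains all lines, and strict lifts show that $\pi$ is onto. So Lemma \ref{lem-key} applies.

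(ii) If $\varphi=0$, this is Lemma \ref{lem-pres}. Otherwise consider a step $S\subset S\cup w$ of (i), and write $M$ for $\varphi(w)>0$. Call a polygon with vertices $0,x_1,\dots,x_m,w$ \emph{basic} if $0\le\varphi(x_i)<M$ and $w-x_i\in S$ for all $i$. We show by induction on $m=n-1$ that $Q_{S\cup w}/Q_S$ is spanned by the basic polygons and, if $M>1$ and $m\le4$, the cycles in the Appendix. All of these are sums of polygons in $\{|\varphi|\le M\}$. By Lemma \ref{lem-key} and \eqref{in}, we must obtain the products in $J$ from their $\ini$, and $\ker\pi$ from their $\delta_w$.

By \eqref{delta} and \eqref{in}, $\ini$ of a basic polygon is the reversed symbol of the iterated integral from $0$ to $w$ with singularities $x_1,\dots,x_m$. These symbols multiply by shuffling the $x_i$, so their span is closed under products. The remaining products are in Group IV of the Appendix.

Now work in $Q^S(\bar L)$ modulo $\delta_w$ of our cycles. To see that $\pi$ becomes injective, it suffices to check the following.
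\begin{itemize}
\item[(a)] Every element is a combination of strict polygons.
\item[(b)] All strict lifts of a polygon are equal.
\item[(c)] These lifts satisfy the relations of Lemma \ref{lem-pres}.
\end{itemize}
For (a), by induction we need only treat the cycles attached to an earlier line $w'$ with $\varphi(w')=M$. Take a basic one, with vertices $x_0=0,x_1,\dots,x_{m-1},w'$, and put $y_i=x_i+w-w'$. The polygon $0,y_0,\dots,y_{m-1},w$ is basic. Its $\delta_w$ is the difference of the given polygon and a strict one.

If $M=1$, all strict polygons lie in the single lift $\ker\varphi$, on which $\pi$ is injective, and we are done. If $M>1$, Groups I, II and III of the Appendix give (b), (c) and the rest of (a).
\end{proof}

For an admissible $S$ and a nonzero form $\lambda:L\to\Z$ we define the \emph{box}
\[
S_\lambda=\{v\in S:\lambda(v)=0\}\cup\{v\in S:\lambda(v)=1,\ \varphi(v)<M\}.
\]

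\begin{lemma}\label{lem-box}
Let $n\le6$. Every box is Koszul. If $w\notin S$, $\varphi(w)=M$ and $\lambda(w)=0$, then $S_\lambda$ and $w$ satisfy the hypotheses of Lemma \ref{lem-key}.
\end{lemma}
\begin{proof}
Start from the Koszul set $S^0=\{\lambda=0,\ |\varphi|<M\}$, and use Lemma \ref{lem-key} repeatedly. When we add $v$ with $\lambda(v)=1$, we identify $L/v$ with $\ker\lambda$.

First add those $v$ with $0\le\varphi(v)<M$. The image of the current set is $S^0$, so $\pi$ is onto.

Next add those with $\varphi(v)=-a$, for $a=1,\dots,M$ in turn. The image is now $\{|\varphi|<M+a\}$. By Lemma \ref{lem-strip} it is Koszul, and we only have to lift polygons whose vertices have $0\le\varphi<M+a$. Replace each vertex $x$ with $\varphi(x)\ge M$ by $x+v$. A difference of vertices then either lies in $S^0$, or has $\lambda=1$ and $-a<\varphi<M$ up to sign. So the lift lies in the current set.

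Finally add the lines with $\lambda=0$ and $|\varphi|=M$, ending with $w$. The image is the slab of $\lambda$. By Lemma \ref{lem-strip} it is Koszul, and strict lifts show that $\pi$ is onto.
\end{proof}

We turn to cohomology. By \cite{BS,PS}, for a rational representation $F$,
\begin{equation}\label{dual}
H_q(\Gamma_r;\St\otimes F)\cong H^{\binom r2-q}(\Gamma_r;E),\qquad E=F\otimes{\det}^{r-1}.
\end{equation}
Restriction to the stabilizer of a line $w$ corresponds to the contraction $\St(L)\to\St(L/w)$. The dimensions in \eqref{dual} do not change if $F$ is replaced by its dual.

\begin{lemma}\label{lem-Eis}
If $d>r$ is even, then
\begin{align*}
\dim H_q(\Gamma_r;\St\otimes\Sym^d)={}&\dim H_q(\Gamma_{r-1};\St)\\
&+\sum_{j\ \mathrm{even}}\dim S_{d+j+2}\cdot\dim H_{q-j}(\Gamma_{r-2};\St\otimes{\textstyle\bigwedge^j}).
\end{align*}
\end{lemma}
\begin{proof}
Take $F=\Sym^dL^*$. Up to a shift, the infinitesimal character of $E^*$ is $\Lambda=\{0,1,\dots,r-2,N\}$, where $N=d+r-1\ge2r$. Let $\cA(\Lambda)$ be the space of automorphic forms on $\Gamma_r\backslash GL_r(\mathbb R)$ with this generalized infinitesimal character. By Franke \cite[Theorem 18]{Fr},
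\[
H^*(\Gamma_r;E_{\mathbb C})=H^*(\mathfrak{gl}_r,O(r);\cA(\Lambda)\otimes E).
\]
Constant terms split into components indexed by ordered partitions $(\Lambda_1|\dots|\Lambda_p)$ of $\Lambda$. Let $n_i$ and $c_i$ be the size and the mean of $\Lambda_i$. Cusp forms are unitary up to a twist, so in a cuspidal component each $\Lambda_i$ is symmetric about $c_i$. The block containing $N$ is therefore $\{N\}$ or some $\{N,a\}$. We claim that the constant terms give an isomorphism
\begin{equation}\label{iso}
\cA(\Lambda)\to\bigoplus_{N\in\Lambda_1,\ |\Lambda_1|\le2}\Ind\big(\cA_{\rm cusp}(\Lambda_1)\otimes\cA(\Lambda\setminus\Lambda_1)\big).
\end{equation}

By Bernstein and Lapid \cite[Theorem 5.3]{BL}, a nonzero form has a nonzero cuspidal component with $c_i+n_i/2\ge c_{i+1}-n_{i+1}/2$ for all $i$. If $N\in\Lambda_{i+1}$, the left side is at most $r-3/2$ and the right side is at least $r-1$. So $N\in\Lambda_1$, and \eqref{iso} is injective.

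Now take $\psi$ in one summand. Its cuspidal exponents on the second factor are block averages of permutations of $\Lambda\setminus\Lambda_1$. Hence, by \cite[I.4.1]{MW}, $\psi$ is bounded on a Siegel set of the Levi subgroup by finitely many characters $\mu+\rho$. Here $\mu$ can be taken arbitrarily close to $(N)$ or $(c_1+\frac12,c_1-\frac12)$ followed by $\Lambda\setminus\Lambda_1$ in decreasing order, and with all $\mu_i-\mu_{i+1}>1$. So the Eisenstein series of $\psi$ is dominated by convergent Borel Eisenstein series. By the Bruhat decomposition, its cuspidal components are those of $\psi$, together with others in which $\Lambda_1$ is not the first block. Thus \eqref{iso} is onto.

It remains to apply \cite[III.3.3]{BW} and Kostant's theorem. The block $\{N\}$ gives the first term. The block $\{N,r-2-j\}$ gives the constituent $\Sym^{d+j}\boxtimes\bigwedge^j$, up to duals and determinants, in degree $2(r-2)-j$ of the cohomology of the unipotent radical. The determinant of that radical changes $\det^{r-1}$ into the twists which \eqref{dual} requires for the two Levi factors. The cuspidal cohomology of $\Gamma_2$ lies in degree $1$ and has dimension $\dim S_{d+j+2}$.
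\end{proof}

\begin{lemma}\label{lem-Z}
Let $r=4$, let $k\ge12$ be even, and put $d=k-4$, so that $N=k-1$. Every cuspidal class in $H^1(\Gamma_2;\Sym^{k-2}\otimes\det)$ is the component of type $(1|2|N,0)$ of a class $Z\in H^3(\Gamma_4;E)$ whose component of type $(N|2,1,0)$ vanishes.
\end{lemma}
\begin{proof}
We may work over $\mathbb C$. Let $\Pi$ be the representation of type $\{N,0\}$ attached to an eigenform $g\in S_k$. Let $\chi_a$ be the character of $GL_1$ of type $\{a\}$, and let $\mathbf 1\subset\Ind(\chi_1\otimes\chi_2)$ be the one-dimensional subrepresentation. The Eisenstein series of $\Ind(\Pi\otimes\mathbf1)$ give a class $Z$ of degree $3$; this is the term $j=2$ above. It has no component of type $(N|2,1,0)$.

Its component of type $(1|2|N,0)$ is given by the intertwining operator which moves $\Pi$ past $\chi_1$ and then past $\chi_2$. The finite places contribute
\[
\frac{L(g,k-2)}{L(g,k-1)}\cdot\frac{L(g,k-3)}{L(g,k-2)}.
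\]
This is nonzero, because the Euler products converge absolutely. Since $0<a<N$, the module $\Ind(\Pi_\infty\otimes\chi_a)$ is irreducible, by Speh's criterion \cite{Mo}. So the two convergent archimedean operators are injective.

We obtain an injection $\Ind(\Pi\otimes\mathbf1)\to\Ind(\mathbf1\otimes\Pi)$. It is bijective, as both sides have the same $O(4)$-types. Passing from $\mathbf 1$ to $\Ind(\chi_1\otimes\chi_2)$ is a restriction in $H^0$ with trivial coefficients. So the component is a nonzero multiple of the class of $g$.
\end{proof}

\section{Proofs of the theorems}\label{sec-proof}
\begin{theorem}\label{thm-St}
Polygons span $Q(\Z^n)$ for $n\le6$. For $n\le7$, the complex $K(\Z^n)$ has homology only in degree $n$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem-strip} it is enough to show that, for $n\le6$, $\varphi\ne0$ and $S$ admissible, $Q_S(L)$ is spanned by cycles lying in boxes of $S$. For $\varphi=0$ and $n\le5$ this statement holds by Lemma \ref{lem-pres}, and it is clear for $n=1$. We use induction on $n$, and add a line $w$ with $\varphi(w)=M$.

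For $\lambda(w)=0$, let $J_\lambda\subset J$ be the space attached to $S_\lambda$. By Lemmas \ref{lem-key} and \ref{lem-box} we must show that $J=\sum J_\lambda$. Products cause no difficulty, because $J_\lambda(U)J(U')\subset J_\lambda(U\oplus U')$ when $\lambda$ is extended by zero. So it suffices to prove that $\pi$ is injective on the quotient of $Q^S(\bar L)$ by the kernels of $\pi$ on the spaces $Q^{S_\lambda}(\bar L)$.

By induction, $Q^S(\bar L)$ is spanned by cycles $y$ lying in boxes of lifts of $\bar L$. Extend the form $\lambda$ of such a box by $\lambda(w)=0$. Then $\pi(y)$ is a combination of polygons in the slab of $\lambda$, and their strict lifts lie in $S_\lambda$. So the quotient is spanned by strict polygons. Each polygon of $\bar L$ lies in a slab, so all its strict lifts become equal. Each relation in Lemma \ref{lem-pres} lies in a slab, so it holds in the quotient. Hence $\pi$ is injective.
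\end{proof}

The sharbly resolution of $\St(L)$ has in degree $q$ the wedges $\omega$ of $n+q$ lines spanning $L_\Q$. It consists of projective $\Q\Gamma$-modules. Tensor it with $\Sym L^*_\Q$, take $\Gamma$-coinvariants, and sum over all ranks. Under the wedge product we get a commutative differential graded algebra $\cB$, with cohomological degree $e=n-q$. Define $\cH$ in the same way with coefficients $\Q$. Define $\cM$ with coefficients $\bigwedge L^*_\Q$, where now $e=n-q-j$ on $\bigwedge^j$.

In rank $n$, the bar complex $\BAR\cB$ computes the homology of $\Gamma$ with coefficients in $K(L)\otimes\Sym L_\Q^*$. By Theorem \ref{thm-St}, in ranks at most $7$,
\begin{equation}\label{bar}
H^e(\BAR\cB)=0\quad(e>0),\qquad H^0(\BAR\cB)^*=\Hom_\Gamma(P,\Sym L_\Q).
\end{equation}
Likewise the $\bigwedge^j$-part of $\BAR\cM$ has cohomology only in degrees at most $-j$. From now on all ranks are at most $7$.

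The formula
\[
\omega\otimes F\mapsto\sum_U\pm(\omega_U\otimes F|_U)\otimes\omega_{L/U}
\]
separates the lines inside a summand $U$ from the images of the others. With trivial coefficients it makes $\cH$ a connected differential graded Hopf algebra \cite{AMP}. Restriction of coefficients is transitive and multiplicative, so it also makes $\cB$ and $\cM$ comodule algebras containing $\cH$. The fundamental theorem of Hopf modules gives isomorphisms of differential graded algebras
\[
\cB\cong\bar\cB\otimes\cH,\qquad\cM\cong\bar\cM\otimes\cH.
\]
The vanishing statements above pass to the retracts $\bar\cB$ and $\bar\cM$.

Let $A=T(V)/(R)$, where $x^{2n}$ has weight $2n+1$ and depth $1$.

\begin{lemma}\label{lem-A}
The Hilbert series of $A$ is congruent to $1/(1-\mathbb Ot+\mathbb St^2)$ modulo $t^8$.
\end{lemma}
\begin{proof}
The element $-1\in\Gamma$ fixes all lines. So in positive rank $\bar\cM$ involves only even $j\ge2$, and $\BAR\bar\cM$ has cohomology only in degrees at most $-2$. By induction on the rank, $\bar\cM$ has cohomology only in degrees at most $-1$ in positive rank.

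Fix a polynomial degree $d$. Multiply the formula of Lemma \ref{lem-Eis} by $t^ru^{r-q}$, sum over $q$ and $r<d$, and divide by the Poincar\'e series of $\cH$. We find that for $r<d$ the cohomology of $\bar\cB$ consists of the following.
\begin{itemize}
\item One class with $r=e=1$, if $d$ is even.
\item $\dim S_{d+2}$ classes with $r=e=2$.
\item Classes with $r\ge3$ and $e\le1$.
\end{itemize}

Let $B$ be the homology of $\bar\cB$ at $q=0$. It is generated in rank one, by Theorem \ref{thm-St}, so it lives in the range $d\ge2r$. Hence $B=\Q\oplus V^*\oplus R^*$; the relation \eqref{period} is the three-term relation in $\St(\Z^2)$. Let $\cB'\subset\bar\cB$ be the subalgebra where $d\ge2r$, and let $\mathcal I$ be the kernel of $\cB'\to B$. Then $\mathcal I$ vanishes in rank one and has cohomology only in degrees at most $1$.

We show by induction on $r$ that $\BAR B$ has cohomology only in degree $0$. Split $\cB'=B\oplus\mathcal I$ as complexes. Filter $\BAR\cB'$ by the total rank of the letters from $\mathcal I$, and then by their number. The pieces are
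\begin{equation}\label{pieces}
\BAR B\otimes(\mathcal I[1]\otimes\BAR B)^{\otimes p},\qquad p\ge0.
\end{equation}
By induction, those with $p\ge1$ have no cohomology in positive degree. So $H^e(\BAR\cB')\to H^e(\BAR B)$ is onto for $e\ge0$. This map factors through $H^e(\BAR\bar\cB)$, which is zero for $e>0$. This completes the induction.

Since $H^0(\BAR B)=A^*$, the lemma follows by taking Euler characteristics.
\end{proof}

The spaces $\mathfrak l_n=\Hom_\Gamma(Q(L),\Sym L_\Q)$ form a Lie subalgebra of the convolution algebra in \eqref{bar}. For $g$ of rank one, $[F,g](z)=\sum_\ell F(\delta_\ell z)g(\ell)$. Evaluation on a polygon turns $F$ into a function of the vertices $x_1,\dots,x_n$. By \eqref{delta}, it turns this bracket, up to sign, into the Ihara bracket with $g$ \cite[\S6]{Br2}. We use the same bracket for values in rational functions and rational $1$-forms.

We need Brown's formula \cite[Theorem 1.2 and \S8]{Br3}; see also \cite{Br4}. It states that
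\begin{gather*}
\fc(f)=\sum c_{ij}\{x^{2i},\xi_j\},\\
\xi_j=\sum_{\substack{a+b=j\\a,b\ge1}}\frac{B_{2a}B_{2b}}{24\,b\,B_{2j}}\binom{2j}{2a}\{x^{2a},\{x^{2b},x^{-2}\}\}\qquad(j\ge2).
\end{gather*}
Here the $B_{2a}$ are Bernoulli numbers, and $\xi_1$ is a rational multiple of
\[
z_3=\frac43+\frac{v_1}{v_3}+\frac{v_3}{v_1}+\frac{v_0}{v_2}+\frac{v_2}{v_0}.
\]

\begin{lemma}\label{lem-c}
Let $0\ne f\in R$ have degree $k-2$. Then $\fc(f)\in\mathfrak l_4$, and there is a class $Z\in H^1(\bar\cB)$ of rank $4$ such that $[Z]\in H^0(\BAR\cB)$ pairs nontrivially with $\fc(f)$.
\end{lemma}
\begin{proof}
\emph{Step 1. A resolution.} By Koszul duality, the Chevalley--Eilenberg complex $\bigwedge Q$ resolves $\St$, with $Q(\Z^n)$ in degree $n-1$. The function $z_3$ satisfies the insertion relation for sides. It takes the value $4$ on the sum of the three quadrilaterals with given vertices.

We therefore enlarge $Q$ in rank $3$, by requiring all these sums to equal one element $h$ in place of $0$. By \eqref{delta}, $\delta_\ell$ sends a vertex insertion relation of rank $4$ to zero or to a difference of two such sums. It sends side insertion relations to combinations of side insertion relations. So, by Lemma \ref{lem-pres}, the cobracket of $Q(\Z^4)$ lifts. Adjoin to each lattice of rank $3$ an element $h'$ of degree $3$ with boundary $h$. We get a resolution $\cC(L)$ of $\St(L)$ in ranks at most $4$.

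Now $\alpha=\sum c_{ij}\,x^{2i}\wedge\xi_j$ is a $2$-cochain on $\cC(\Z^4)$. Its coboundary equals $\pm\fc(f)$ on $Q(\Z^4)$, so $\fc(f)\in\mathfrak l_4$. On $\ell\wedge h'$ it equals a constant times $\ell^{k-4}$.

\emph{Step 2. Polar parts.} Let $\eta$ be an equivariant functional on $Q$ with values in polynomial $1$-forms. On a polygon $z$ of the next rank put
\[
\eta^\sharp(z)=\sum_{w\text{ a side}}w^{-1}\iota\,\eta(z\bmod w),
\]
taken modulo polynomials. Here $\iota$ is contraction with the vector field which moves only the merged vertex.

By \eqref{delta}, for $g\in V$ the polar part of $[g,x^{-2}]$ is $-(dg)^\sharp$. Also, if $F$ has polar part $\eta^\sharp$, then $[F,g]$ has polar part $[\eta,g]^\sharp$. Indeed, deleting a vertex which is not on $w$ commutes with reduction modulo $w$. The factor $g(v_i)-g(v_{i+1})$ cancels the pole along the diagonal $v_i+v_{i+1}$.

Put $\theta=dx/x$ and $H=\frac x2\coth\frac x2$. On a triangle with sides $x,y,z$, the form $x\,dy-y\,dx$ is cyclically invariant, and $\sum\coth\frac x2\coth\frac y2=-1$. Hence $[H,H\theta]=\pm\frac14(x\,dy-y\,dx)$. Since $[1,\cdot]=0$, we get for $j\ge2$
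\[
\sum_{a+b=j,\ a,b\ge1}\binom{2j}{2a}B_{2a}B_{2b}\,[x^{2a},x^{2b}\theta]=-B_{2j}[x^{2j},\theta].
\]
Thus $\xi_j$ has polar part $\kappa[x^{2j},\theta]^\sharp$, where $\kappa=\pm\frac1{12}$ does not depend on $j\ge2$.

We have $[x^2,\theta]=\pm3(x\,dy-y\,dx)$. So $\xi_1$ has polar part $\kappa'[x^2,\theta]^\sharp$ for some $\kappa'$. The Jacobi identity gives $\sum c_{ij}[x^{2i},[x^{2j},\theta]]=0$. Since $\fc(f)$ is a polynomial for $k=12$ and $[x^8,[x^2,\theta]]\ne0$, we conclude that $\kappa'=\kappa$.

Therefore the polar part of $\alpha$ is obtained by applying $\sharp$ to the second factor of
\[
\beta=\kappa\sum c_{ij}\,x^{2i}\wedge[x^{2j},\theta].
\]
This is a $1$-cocycle on $\cC(\Z^3)$ with values in polynomial $1$-forms. It is a nonzero multiple of the coboundary of $f\wedge\theta$.

\emph{Step 3. Two connecting maps.} Fix a line $w$, and let $\fn=\Hom(\bar L,\Q w)$ be the unipotent radical of its stabilizer. Let $\tau$ be the class of the extension
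\[
0\to\fn\to\Hom(L,\Q w)\to\Q\to0.
\]
Define $\epsilon:\cC(L)\to\cC(\bar L)\otimes\Hom(L,\Q w)$ by $\epsilon(w\wedge y)=\pi(y)\otimes p_y$, where $p_y$ is the projection along the summand of $y$, and by zero on the other terms. Its image in $\cC(\bar L)$ is a chain map which lifts the contraction of $\St$. So $\mu=\epsilon\partial-\partial\epsilon$, with the usual signs, represents the product of the contraction with $\tau$.

By \eqref{delta}, $\mu$ sends a polygon with side $w$ to its reduction, tensored with the vector field of Step 2. In a wedge product this vector field is extended by zero on the other factors. Hence the polar part of $\alpha$ along $w$ is $\pm w^{-1}\beta\circ\mu$.

Put $W=\Sym L_\Q$. By naturality, the class of $\partial\alpha$ in $\Ext^3_\Gamma(\St,W)$ is corestricted from the stabilizer of $w$. It comes from the image of $\tau\cup\beta$ under the connecting map of $W\subset w^{-1}W$. On $\fn$-cohomology this connecting map is
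\[
H^1(\fn;w^{-1}W/W)=\Omega^1(\bar L)\xrightarrow{\ d\ }\Omega^2_{\rm cl}(\bar L)\subset H^2(\fn;W),
\]
where $\Omega^2_{\rm cl}$ denotes closed polynomial $2$-forms. The target is the Kostant constituent of type $(1|N,2,0)$. So our class is the corestriction of $d\beta\in\Ext^1_{\Gamma_3}(\St,\Omega^2_{\rm cl})$.

We repeat this in rank $3$. The cocycle $d\beta$ is a nonzero multiple of the coboundary of $df\wedge\theta$, whose polar part along a line $w$ is $df\wedge dw/w$. So it is corestricted from the image of $f$ under the connecting map
\[
\Sym^{k-2}\to H^1(\fn;\Omega^2_{\rm cl}).
\]
This map is nonzero. Otherwise some $dg\wedge dw/w+\omega$ would be $\fn$-invariant, with $g\neq0$ and with $\omega$ a polynomial form not involving $w$. For each $\nu\in\bar L^*$ this means
\[
d(\partial_\nu g)\wedge dw+dw\wedge\iota_\nu\omega+w\,d\iota_\nu\omega=0.
\]
The last term forces $\omega=0$, since its coefficient has degree $k-4>0$, and then $g=0$. So the connecting map is an isomorphism onto the constituent of type $(2|N,0)$.

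\emph{Step 4. The pairing.} We have written the class of $\fc(f)$ as the sum of two corestrictions. One comes from a nonzero multiple of $f$ in type $(1|2|N,0)$. The other comes from the terms $\ell\wedge h'$ and has type $(N|2,1,0)$.

By the Eichler--Shimura isomorphism, the only even period polynomials orthogonal to cuspidal cohomology are the multiples of $x^{k-2}-y^{k-2}$. The nonzero ones do not lie in $R$. So Lemma \ref{lem-Z} gives a class $Z\in H_3(\Gamma_4;\St\otimes W^*)\subset H^1(\cB)$ with $\pg{Z,\fc(f)}\ne0$.

The sharbly algebra is free on projective modules, so it maps multiplicatively to $\bigwedge Q$. This identifies our pairing, up to sign, with the one in \eqref{bar}. Products vanish in the cohomology of $\BAR\cB$, so we may replace $Z$ by its component in $H^1(\bar\cB)$.
\end{proof}

Let $\mathcal U$ be the free product of $A$ with the tensor algebra on a copy of $R$ placed in depth $4$. By Lemma \ref{lem-A}, its Hilbert series is
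\begin{equation}\label{U}
\frac1{1-\mathbb Ot+\mathbb St^2-\mathbb St^4}\pmod{t^8}.
\end{equation}

We recall from \cite{Br1,Br2} that $\mathcal Y=\cZ^{\mathfrak m}/\zeta^{\mathfrak m}(2)\cZ^{\mathfrak m}$ is dual to $U(\mathfrak g)$, and that its depth-graded is dual to $U(\mathfrak d)$. The coaction respects depth and gives an isomorphism $\cZ^{\mathfrak m}\cong\mathcal Y\otimes\Q[\zeta^{\mathfrak m}(2)]$. Positive powers of $\zeta^{\mathfrak m}(2)$ have depth exactly one. Hence
\begin{equation}\label{zeta2}
\dim D_r\cZ^{\mathfrak m}_N=\dim D_r\mathcal Y_N+\sum_{j\ge1}\dim D_{r-1}\mathcal Y_{N-2j}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-upper}]
Give $U(\mathfrak g)=T(V)$ the smallest multiplicative decreasing filtration with $V$ in step $1$ and $R$ in step $4$. It is contained in the depth filtration, and its associated graded algebra is a quotient of $\mathcal U$. So $\dim D_r\mathcal Y_N$ is at most the dimension of the part of $\mathcal U$ of weight $N$ and depth at most $r$. Now use \eqref{U} and \eqref{zeta2}.
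\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Lie}]
Map $\mathcal U$ to the algebra $\Hom_\Gamma(P,\Sym L_\Q)$, using $\fc$ on the new generators. We claim that this map is injective in depth $r\le6$. There
\[
\mathcal U_r=A_r\oplus\bigoplus_{i+j=r-4}A_i\otimes R\otimes A_j.
\]
No piece in \eqref{pieces} has cohomology in positive degree. So every class of degree $0$ in a piece is the leading term of a cycle of $\BAR\cB'$. We get cycles with leading term $\gamma$ for each $\gamma\in A_r^*$. We also get cycles with leading term $[\gamma|Z|\gamma']$, for $\gamma\in A_i^*$, $\gamma'\in A_j^*$ and $Z$ as in Lemma \ref{lem-c}. Note that $Z$ lies in $\mathcal I$, because $k-4\ge8$.

Products are evaluated by deconcatenation, and $\mathcal I$ vanishes in rank one. So a cycle of the second kind vanishes on $A_r$, and on the summands with other values of $i$. On $u\,\fc(f)\,u'$ it takes the value $\pm\gamma(u)\pg{Z,\fc(f)}\gamma'(u')$. A cycle of the first kind restricts to $\gamma$ on $A_r$. The claim now follows from Lemma \ref{lem-c}.

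Thus the Lie algebra in the statement embeds in $\mathfrak l$ in depths at most $6$. In these depths it is spanned by iterated brackets of generators with elements of $V$. So evaluation on polygons maps it to $\mathfrak d$, and this map is injective by Theorem \ref{thm-St}. Hence $\mathcal U$ embeds in $U(\mathfrak d)$ in depths at most $6$. The upper bound in the previous proof forces equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Theorem \ref{thm-Lie}, the Hilbert series of the depth-graded of $\mathcal Y$ agrees with \eqref{U} modulo $t^7$. By \eqref{zeta2}, passing to $\cZ^{\mathfrak m}$ multiplies it by $1+\mathbb Et$.
\end{proof}

\section{Appendix}
Here we complete the proof of Lemma \ref{lem-strip}(ii). We have $m\le4$, and we divide $\varphi$ by $M$, so that $\varphi(w)=1$. Define
\[
\pg{a_1,\dots,a_p;b,c}=\pg{a_1,\dots,a_p,b,c}+\pg{a_1,\dots,a_p,c,b}.
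\]
By \eqref{rec} and induction, the letter $b+c$ cancels in this sum. In each cycle below $|\varphi(b+c)|\le1$, and all other sides and diagonals belong to $S\cup w$. The formulas for $\delta_w$ follow from \eqref{delta} and the insertion relations. Throughout,
\[
\varphi(u_1)=\varphi(u_2)=\varphi(u_3)=-\tfrac12,\qquad\varphi(b)=\varphi(c)=0.
\]

\medskip\noindent Group I (change of lift).
Group the vertices of a polygon by the value of $\varphi$ modulo $1$. Its strict lifts form a cycle, in which consecutive lifts differ by moving one group by $w$. We may omit the move of one largest group. A single vertex is moved by a basic polygon. What remains is to move a pair, and by the vertex relations we may suppose the pair adjacent.

For $m=3$ this is needed only when there are two pairs. With $-1<\varphi(a)<0$ we use
\[
T_1(w)=\pg{w,a;b,c},\qquad\delta_wT_1(w)=\pg{b,a,c}-\pg{b,a+w,c}.
\]
For $m=4$ we use, whenever both polygons on the right are strict,
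\[
\delta_w\pg{a_1,a_2,a;b,w}=\pg{a_1,a_2,a,b}-\pg{a_1,a_2,a+w,b}.
\]

\medskip\noindent Group II (relations).
Polygons with the same vertices have a common strict lift. So only the side insertion relations for $m=3,4$ need attention. We use $T_2(w)=\pg{u_3,w;u_1,u_2}$ and, for $|\varphi(v)|<\frac12$, the cycle $T_3=\pg{v,u_3,w;u_1,u_2}$. They satisfy
\begin{align*}
\delta_wT_2(w)={}&\pg{u_3,u_1+w,u_2}+\pg{u_3,u_2+w,u_1}+\pg{u_1,u_3+w,u_2},\\
\delta_wT_3={}&\pg{u_2,v,u_3+w,u_1}+\pg{v,u_2,u_3+w,u_1}\\
&+\pg{v,u_3,u_2+w,u_1}+\pg{v,u_3,u_1+w,u_2}.
\end{align*}
All polygons on the right are strict, and modulo $w$ both sums are insertion relations.

Let $1>\chi_1\ge\dots\ge\chi_{m+1}\ge0$ be the values of $\varphi$ modulo $1$ on the sides. After negating all sides if necessary, their sum is at most $2$. If it is $0$, lift the sides with $\varphi=0$. If it is $1$, subtract $1$ from $\chi_1$. If it is $2$ and $\chi_1+\chi_2>1$, subtract $1$ from $\chi_1$ and $\chi_2$. In each case all polygons with these sides become strict together.

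So suppose that the sum is $2$ and $\chi_1+\chi_2\le1$. For $m=3$ all $\chi_i$ equal $\frac12$, and $T_2(w)$ gives the relation.

Let $m=4$. Denote by $(ij|kl)$ the insertion of the fifth side into the quadrilateral with opposite pairs $ij$ and $kl$. These $15$ relations are the edges of the Petersen graph on the pairs $ij$. With suitable signs the three at any vertex add up to zero. So it is enough to verify a set of them whose complement is a forest.
\begin{itemize}
\item Suppose $\chi_3<\frac12$. Subtract $1$ from $\chi_1$ and $\chi_j$. Then only the sum of these two sides has $|\varphi|\ge1$, so the relations at the vertex $1j$ hold. Three disjoint edges remain.
\item Suppose $\chi_1=\chi_2=\chi_3=\frac12$ and $\chi_5>0$. In the same way the relations at $12$, $13$ and $23$ hold. A hexagon remains, and $T_3$ gives its edge $(14|35)$.
\item Suppose $\chi=(\frac12,\frac12,\frac12,\frac12,0)$. Then $T_3$ gives every $(i5|kl)$. Three disjoint edges remain.
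\end{itemize}

\medskip\noindent Group III (earlier lines).
Let $w'\in S$ with $\varphi(w')=1$. In rank at most $4$, the cycles attached to $w'$ which are not basic are $T_1(w')$ and $T_2(w')$. Put $y=w'-w$. Then
\begin{align*}
\delta_w\pg{-w,w',a;b,c}&=\pg{y,a;b,c}-T_1(w'),\\
\delta_w\pg{u_3,y,w;u_1,u_2}&=\pg{u_3,y,u_1+w,u_2}+\pg{u_3,y,u_2+w,u_1}-T_2(w').
\end{align*}
The other terms on the right are sums of strict polygons.

\medskip\noindent Group IV (products).
In rank one, $J$ is spanned by the elements $[x]-[w-x]$ with $0\le\varphi(x)<1$ and $w-x\in S$. Suppose that two consecutive sides $p,q$ of a polygon $z$ have sum $w$, and let $z'$ be the polygon obtained by merging them. By \eqref{delta}, \eqref{in} and induction,
\[
\ini(z)=([q]-[p])\sh\ini(z').
\]
Hence the products of $[x]-[w-x]$ with $\ini T_1(w)$ and $\ini T_2(w)$ are, up to sign,
\[
\ini\pg{w-x,x,a;b,c}\qquad\text{and}\qquad\ini\pg{u_3,x,w-x;u_1,u_2}.
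\]
For $m\le4$, all other products involve basic polygons only.

\end{document}
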